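\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareMathAlphabet{\cyr}{U}{wncy}{m}{n}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\E{\mathbf E}\def\PP{\mathbf P}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fd{\mathfrak d}\def\fe{\mathfrak e}
\def\ff{\mathfrak f}\def\fn{\mathfrak n}\def\fo{\mathfrak o}
\def\fp{\mathfrak p}\def\fq{\mathfrak q}
\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cG{\mathcal G}\def\cP{\mathcal P}
\def\Sha{\cyr{X}^2_\omega(\widehat T)}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\err}{err}

\begin{document}
\title[Points of small degree on $N_{K/k}(\Xi)=P(t)$]{Rational points and closed points of small degree on $N_{K/k}(\Xi)=P(t)$}
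\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{section}{-1}

\begin{abstract}
We extend Wei's theorems on the equation $N_{K/k}(\Xi)=P(t)$ over a number field $k$ in two directions.
\begin{enumerate}[(i)]
\item Under Schinzel's hypothesis, a single Galois-theoretic condition implies that the Brauer-Manin obstruction is the only one for rational points. It covers Wei's three classes and new ones, such as dihedral extensions of odd degree with arbitrary $P(t)$.
\item Unconditionally, if $K/k$ has large degree and symmetric or alternating Galois group, closed points of degree $e$ satisfy the Hasse principle and weak approximation when $\deg P\leq 2e+2$.
\end{enumerate}
The endpoint in (ii) lies on the square-root barrier of the sieve. We reach it by showing that the divisors of a typical value are smoothly distributed.
\end{abstract}
\maketitle

\section{Introduction}

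A variety over a number field $k$ may have points in every completion $k_v$ and none in $k$. Even when it has rational points, they may fail to approximate given local points. Colliot-Th\'el\`ene conjectured that for smooth proper rationally connected varieties the Brauer-Manin obstruction accounts for both failures. There is a parallel conjecture for zero-cycles. Between the two lies the question of closed points of a prescribed degree $e$, which becomes harder as $e$ decreases.

This paper concerns the equation
\begin{equation}\label{main}
N_{K/k}(\Xi)=P(t),
\end{equation}
where $K$ is an \'etale $k$-algebra of degree $n\geq1$ and $P(t)=c\prod_i p_i(t)^{e_i}$ is nonconstant. The $p_i(t)$ are distinct, monic and irreducible of degree $d_i$. We fix a root $\theta_i$ of $p_i(t)$ and put $L_i=k(\theta_i)$. Let $V$ be the smooth locus of (\ref{main}), $V^c$ a smooth proper model, and $T=R^1_{K/k}(\mathbb G_m)$.

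Under Schinzel's hypothesis (H), Wei \cite{Wei} proved the conjecture for $V^c$ in three cases:
\begin{enumerate}[(1)]
\item $K/k$ is an abelian field extension and $\Sha_P=\Sha$, that is, $e_i\Sha$ dies over $L_i$ for every $i$.
\item The norm form is $(x_1^2-ax_2^2)(y_1^2-by_2^2)(z_1^2-abz_2^2)$.
\item $K/k$ is non-Galois of prime degree, and for each $i$ either $F\not\subset L_i$ or $K.L_i/L_i$ is abelian. Here $F$ is the maximal abelian subextension of the Galois closure $K^{cl}/k$.
\end{enumerate}
He also proved the analogue for zero-cycles of degree $1$ unconditionally. Harpaz and Wittenberg \cite{HW} have since proved that analogue for all $K$ and $P(t)$. Their method, like Salberger's device, uses closed points of degree about $\sum d_i$ or more. Under (H), Harpaz, Wei and Wittenberg \cite{HWW} treated all rationally connected fibrations whose fibres are split by cyclic extensions or by solvable extensions of prime degree.

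In Section 1 we introduce a condition (C) on cosets of the commutator subgroup of $\Gal(\bar k/L_i)$. In Section 3, we prove:

\begin{thm}\label{A}
Assume {\rm(H)}. If {\rm(C)} holds, then the Brauer-Manin obstruction is the only obstruction to the Hasse principle and weak approximation on $V^c$. Condition {\rm(C)} holds in the cases {\rm(1), (2), (3)}, and also in the following cases:
\begin{enumerate}
\item[(4)] $P(t)$ is arbitrary, and the Galois group acts on the $n$ embeddings of $K$ through $\Z/n\rtimes H$, where $H\subset(\Z/n)^\times$ and $u-1$ is invertible for every $u\neq1$ in $H$. This includes the dihedral groups of odd degree.
\item[(5)] $K=k[x]/(x^n-a)$ with $n$ odd, and every $L_i$ has a real place.
\end{enumerate}
\end{thm}

Our main result is unconditional. Let $\kappa(K/k)$ be the proportion of elements of $\Gal(K^{cl}/k)$ whose cycle lengths on the embeddings of $K$ have a common factor greater than $1$. In Sections 2 and 4, we prove:

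\begin{thm}\label{B}
Let $d,e\geq1$. There is $\kappa_1>0$, depending only on $d$, $e$ and $[k:\Q]$, with the following property. Let $K/k$ be a field extension with $\kappa(K/k)\leq\kappa_1$ and $\Sha=0$. Let $P(t)$ have degree $d$, and suppose that $d\leq 2e+2$, or more generally that
\begin{equation}\label{budget}
\sum_i\max(d_i-e-1,0)\leq e+1.
\end{equation}
If $V^c$ has an effective zero-cycle of degree $e$ over every $k_v$, then $V$ has a closed point of degree $e$. It can be chosen arbitrarily close to the given cycles at finitely many places.
\end{thm}

\begin{cor}\label{C}
Let $K/k$ be a field extension of degree $n$. Suppose that $\Gal(K^{cl}/k)$ is $S_n$ or $A_n$, or that $n$ is prime and $K=k(\sqrt[n]{a})$. Suppose that $n$ is large in terms of $d=\deg P$ and $[k:\Q]$.
\begin{enumerate}[(a)]
\item If $V$ has points everywhere locally and $d\geq3$, then $V$ has a zero-cycle of degree $1$ which is the difference of two closed points of degree at most $\lceil d/2\rceil$.
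\item If all the $p_i(t)$ have degree at most $2$, apart from either one quartic or at most two cubics, then $V^c$ satisfies the Hasse principle and weak approximation.
\end{enumerate}
\end{cor}

Earlier unconditional results on rational points cover quadratic $K/k$ with $d\leq4$ \cite{CSS}, and, over $\Q$, arbitrary $K$ with $P(t)$ quadratic \cite{DSW} or split \cite{BM}. Achenjang and Woo \cite{AW} recently treated conic bundles over $\Q$ with linear factors and one imaginary quadratic factor.

The closest work to Theorem \ref{B} is that of Irving \cite{Ir}, who introduced the sieve approach, and of Shute \cite{Sh}, who introduced the quantity $\kappa(K/k)$. For $k=\Q$ and $e=1$, Shute allows any number of factors of degree at most $2$. He also allows cubic factors when the primes to be sifted lie in a few arithmetic progressions. His constants are explicit and far better than ours.

We do not prove the full conjecture for (\ref{main}), even under (H). Condition (C) fails, for instance, for a biquadratic field and a general $P(t)$. The constant $\kappa_1$ is very small, and we have not computed it.

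\section{Some recollections on norm tori, and some complements}

Write $\Gamma_L=\Gal(\bar k/L)$ and $I={\rm Hom}_k(K,\bar k)$. For $\sigma\in\Gamma_k$, let $\delta(\sigma)$ be the greatest common divisor of the cycle lengths of $\sigma$ on $I$. The finite group $\Sha$ consists of the classes in $H^2(k,\widehat T)$ which vanish on every procyclic subgroup.

Since $\widehat T=\Z[I]/\Z$ and $H^3(k,\Z)=0$, the map $H^1(K,\Q/\Z)=H^2(k,\Z[I])\to H^2(k,\widehat T)$ is onto. Fix a finite set $\mathcal X\subset H^1(K,\Q/\Z)$ lifting generators of $\Sha$, and put $A_\chi=\Cor_{K/k}(\Xi,\chi)$. For $a\in k^\times$, the classes $A_\chi$ generate the unramified Brauer group of the torsor $N_{K/k}(\Xi)=a$ modulo constants \cite[Section 2.1]{HWW}. Sansuc's theorem \cite[Theorem 8.12]{San} therefore reads as follows.

\begin{thm}\label{Sansuc}
Let $(\Xi_v)$ be an adelic point of $N_{K/k}(\Xi)=a$ with $\sum_v\inv_vA_\chi(\Xi_v)=0$ for all $\chi\in\mathcal X$. Then there is a rational point arbitrarily close to it at any finite set of places.
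\end{thm}

Each $\chi\in\mathcal X$ defines a $\Gamma_k$-equivariant $\Q/\Z$-torsor $I_\chi\to I$. Over a cycle of $\sigma$ of length $f$, the element $\sigma^f$ acts by a translation. The class of $\chi$ vanishes on the closed subgroup generated by $\sigma$, so there is $x\in\Q/\Z$ such that this translation is $fx$ for every cycle. If $\delta(\sigma)\mid j$, we put
$$\chi(\sigma,j)=jx.$$
This is an integral combination of the translations. Hence it is well defined and is killed by the order of $\chi$.

Let $v$ be a finite place at which $K$ and $\chi$ are unramified. Then $a\in k_v^\times$ is a norm if and only if $\delta({\rm Fr}_v)\mid v(a)$. In that case every $\Xi$ of norm $a$ satisfies
\begin{equation}\label{local}
\inv_vA_\chi(\Xi)=\sum_{w\mid v}w(\Xi)\chi({\rm Fr}_w)=\chi({\rm Fr}_v,v(a)).
\end{equation}

Our condition is the following.
\begin{enumerate}
\item[(C)] For each $i$ there is a coset $C_i$ of the closed commutator subgroup of $\Gamma_{L_i}$ such that $\delta(\sigma)\mid e_i$ for all $\sigma\in C_i$, and $\sigma\mapsto\chi(\sigma,e_i)$ is constant on $C_i$ for each $\chi\in\mathcal X$.
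\end{enumerate}
It does not depend on $\mathcal X$, since two lifts of a class differ by a character of $\Gamma_k$.

\begin{prop}\label{cases}
Condition {\rm(C)} holds in the cases {\rm(1)--(5)}.
\end{prop}
\begin{proof}
(1) Take the trivial coset; it acts trivially on $I$. Over $L_i$, the class $e_i\chi$ comes from a character $\psi$ of $\Gamma_{L_i}$. So $\chi(\sigma,e_i)=\psi(\sigma)=0$ on this coset.

(2) The group $\Sha$ is generated by the character which is $b$ on the first factor of $K$ and trivial on the others \cite[Theorem 4.1]{CT}. The action on $I_\chi$ is abelian, so the trivial coset works.

(3) Here $\Sha=0$ \cite[Proposition 9.1]{CTS}. If $K.L_i/L_i$ is abelian, the trivial coset fixes a point of $I$. Otherwise take the coset of an element which is nontrivial on $F$. The commutator subgroup of $\Gal(K^{cl}/k)$ is normal and nontrivial, hence transitive, so it contains all the $n$-cycles of the group. Thus our coset contains no $n$-cycle, and $\delta=1$ on it.

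(4), (5) The group $\Gamma_k$ acts on $I=\Z/n$ by affine maps. Fix $\chi$, and let $\Gamma$ be the image of $\Gamma_k$ in ${\rm Aut}(I_\chi)$. Let $Z\subset B\subset\Gamma$ be the subgroups acting on $I$ trivially and by translations. An element of $Z$ acts by the same translation on all fibres, so $Z$ is central. As $B/Z$ is cyclic, $B$ is abelian. If $\Gamma_{L_i}$ acts on $I$ by translations, the trivial coset therefore works.

Otherwise $\Gamma_{L_i}$ contains an element $\sigma$ with multiplier $u$ such that $u-1$ is invertible. In case (5), take a complex conjugation. Every element with multiplier $u$ has exactly one fixed point, so it has $\delta=1$. The subgroup $B_1=\{[\sigma,b]:b\in B\}$ is normal in $\Gamma$, we have $B=B_1\times Z$, and $\sigma B_1$ consists of $B_1$-conjugates of $\sigma$. Any conjugate of $\sigma$ lies in $\sigma B_1Z$. Hence $\Gamma=B_1\Gamma_0$, where $\Gamma_0$ is the stabilizer of the fixed point of $\sigma$. The group $\Gamma_0$ embeds in $(\Z/n)^\times\times\Q/\Z$, so $[\Gamma,\Gamma]\subset B_1$. Thus the coset of $\sigma$ maps into one conjugacy class of $\Gamma$, on which $\chi(\cdot,e_i)$ is constant.
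\end{proof}

\section{A sieve for the values $G(\theta_i)$}

In this section the $\theta_i$ are integral and $s=e+1$. Let $\Lambda$ be the group of polynomials $G\in\fo_k[t]$ of degree at most $e$. It has rank $N=s[k:\Q]$. Put $\mathfrak O=\prod_i\fo_{L_i}$, $\theta=(\theta_i)_i$, $D_i=[L_i:\Q]$ and $D=\sum D_i$. For an ideal $\fq$ we write $|\fq|$ for its norm, $\tau(\fq)$ for its number of divisors, and $\Omega(\fq)$ for its number of prime factors with multiplicity. The letter $p$ denotes a rational prime.

\begin{thm}\label{sieve}
There is $\kappa_0=\kappa_0(N,D)>0$ with the following property. Assume {\rm(\ref{budget})}. Let $\mathcal B$ be a set of primes of $\mathfrak O$, called bad, such that
$$\sum_{\fp\in\mathcal B,\ |\fp|\leq y}|\fp|^{-1}=\kappa\log\log y+{\rm const}+o(1),\qquad \kappa\leq\kappa_0.$$
Let $S_0$ be a finite set of rational primes. Let $U_p\subset\Lambda\otimes\Z_p$, for $p\in S_0$, be nonempty open sets, and let $U_\infty\subset\Lambda\otimes\R$ be a nonempty open cone. Then there is $G\in\Lambda$ in all these sets such that no bad prime outside $S_0$ divides $G(\theta)$.
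\end{thm}

We shall consider about $X$ polynomials $G$. Divisibility of $G(\theta_i)$ can then be controlled for ideals of norm up to almost $X$, while $G(\theta_i)$ has norm about $X^{d_i/s}$. We have no control over the larger prime factors, so we must find values without any. If $d_i=2s$, this means that all prime factors lie well below the square root of the value. For binary quartic forms, the friability bound of \cite{BBDT} stops just above the square root.

\subsection{Preliminaries}

Unmarked constants depend only on $N$ and $D$. Constants marked $*$ may depend on all the data, and $X$ is large in terms of all the data. This distinction is what makes $\kappa_0$ independent of $\mathcal B$ and of the local conditions. A quantity is \emph{negligible} if it is $O_*((\log X)^{-A})$ for every $A$.

Let $\rho_i(p)$ and $b(p)$ count the primes of norm $p$ in $L_i$ and in $\mathcal B$. Let $S\supset S_0$ be the set of all $p\leq y_0$, with $y_0$ large in terms of the data. We may assume that each $p\notin S$ is unramified in $\mathfrak O$ and prime to $[\mathfrak O:\fo_k[\theta]]$. We may also assume that for $y_0\leq y\leq y'$
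\begin{equation}\label{Mertens}
\sum_{y<p\leq y'}\frac{\rho_i(p)}p=\log\frac{\log y'}{\log y}+O(1),\qquad
\sum_{y<p\leq y'}\frac{b(p)}p=\kappa\log\frac{\log y'}{\log y}+O(1).
\end{equation}
Both errors tend to $0$ as $y\to\infty$. For $p\in S\setminus S_0$, let $U_p$ be the set $G\equiv1\bmod p$. It then suffices to avoid the bad primes outside $S$. From now on, primes and ideals are prime to $S$ unless we say otherwise.

Choose a class $G_0+m_0\Lambda$ inside all the $U_p$, with $m_0$ composed of primes of $S$, on which the valuations of $G(\theta)$ above $S$ are finite and constant. Choose a closed cube $\mathcal C\subset U_\infty$ on which each $\log|N_{L_i/\Q}G(\theta_i)|$ is finite and varies by at most $1/2$. Put
$$Y=X^{1/N},\qquad\lambda=\log X,\qquad\alpha_i=\min(1,d_i/s).$$
Let $G$ be uniformly distributed in $(G_0+m_0\Lambda)\cap Y\mathcal C$, with probability $\PP$ and expectation $\E$. Let $\ff=\prod\ff_i$ be the part of the ideal $(G(\theta))$ prime to $S$, where $\ff_i$ belongs to $L_i$. Then $|\ff_i|\asymp_*X^{d_i/s}$.

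For any ideal $\fq$ of finite index, put $\Lambda_\fq=\{G\in\Lambda:G(\theta)\in\fq\}$ and $g(\fq)=[\Lambda:\Lambda_\fq]^{-1}$. By \emph{the model} we mean that $G$ is instead Haar distributed in $\prod_{p\notin S}\Lambda\otimes\Z_p$. In the model, the parts of $\ff$ above different $p$ are independent, and $\fq\mid\ff$ with probability $g(\fq)$. We put $\err(\fq)=\PP(\fq\mid\ff)-g(\fq)$.

If $|\fq|=p$, then $g(\fq)=1/p$. Suppose $|\fq|$ is a higher power of $p$, and let $j$ be the largest exponent in $\fq$. The image of $\Lambda$ in $\mathfrak O/\fq$ contains $1$ and generates the ring, so $g(\fq)\leq p^{-\max(j,2)}$. There are at most $(j+1)^D$ such ideals, each of norm at most $p^{jD}$. As $y_0$ is large, we get
\begin{equation}\label{powers}
\sum_{|\fq|=p^\nu,\ \nu\geq2}g(\fq)\,|\fq|^{1/(8D)}\,2^{13\Omega(\fq)}\ll p^{-3/2}.
\end{equation}
Above $p\in S$ we still have $g(\fq)\leq p^{-j/D}$. Splitting off the part of $\fa$ whose norm is squarefree and prime to $S$, we deduce that
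\begin{equation}\label{dyadic}
\sum_{Q<|\fa|\leq2Q}g(\fa)\ll_*1,
\end{equation}
where $\fa$ runs over all ideals of $L_i$, prime to $S$ or not.

The next lemma is a level of distribution in the style of Daniel \cite{Da} and Maynard \cite{May}. We need a version that loses no logarithm.

\begin{lem}\label{level}
Let $\fa$ run over ideals of $L_i$, where $d_i\leq2s$.
\begin{enumerate}[(a)]
\item If $d_i>s$ and $\mathcal E$ is a set of ideals with norms in some interval $(Q,2Q]$, then for every ideal $\fe$
$$\sum_{\fa\in\mathcal E}|\err(\fa\cap\fe)|\ll_*\#\mathcal E/X+(\#\mathcal E/X)^{1/N}.$$
\item We have $\sum_{|\fa|\leq Q}|\err(\fa\cap\fe)|\ll_*|\fe|(Q/X^{\alpha_i})^{1/N}$ whenever the right side is at most $1$.
\end{enumerate}
\end{lem}
\begin{proof}
Give $\Lambda$ the maximum norm in some basis. Consider a semialgebraic set of bounded complexity in a ball of radius $y$, and a coset of a lattice whose nonzero vectors have length at least $\mu$. By Davenport's lemma \cite{Dav} in a reduced basis, the number of points of the coset in the set is the volume divided by the determinant, up to $O_*(1+(y/\mu)^{N-1})$.

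Suppose $d_i>s$, so that $G\mapsto G(\theta_i)$ is injective. Let $\mu(\fa)$ be the least length of a nonzero vector of $\Lambda_\fa$. We claim that there is $C_*$ such that
\begin{equation}\label{short}
\#\{\fa:Q<|\fa|\leq2Q,\ \mu(\fa)\leq y\}\leq C_*y^N
\end{equation}
for all $y$ and all $Q=2^\nu$ with $\nu\geq-1$. Here ideals need not be prime to $S$. If (\ref{short}) holds for $Q$, then ordering the ideals by $\mu$ gives
\begin{equation}\label{short2}
\sum_{\fa\in\mathcal E}\mu(\fa)^{1-N}\ll C_*^{1-1/N}(\#\mathcal E)^{1/N}.
\end{equation}

We prove (\ref{short}) by induction on $Q$, and may assume $y\geq1$. Each $\fa$ counted gives a factorization $(G(\theta_i))=\fa\fb$ with $0<\|G\|\leq y$. Here $|\fb|\leq B:=C'_*y^{D_i}/Q$ for some constant $C'_*\geq1$. If $y^N>Q/(2C'_*)$, the claim is trivial, since there are $O_*(Q)$ ideals in the range. Otherwise $D_i\leq2N$ gives $B\leq y^N/2\leq Q/2$, so the induction hypothesis applies to $\fb$.

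For given $\fb$, the vector $G\in\Lambda_\fb$ lies in the region $\|G\|\leq y$, $|N_{L_i/\Q}G(\theta_i)|\leq2Q|\fb|$. By the usual bound for sublevel sets of a nonzero polynomial, its volume is $\ll_*y^N(|\fb|/B)^{c'}$ for some $c'>0$. By (\ref{dyadic}) and (\ref{short2}), the number of pairs $(G,\fb)$ is
$$\ll_*y^N+B+C_*^{1-1/N}y^{N-1}B^{1/N}\ll_*(1+C_*^{1-1/N})y^N,$$
with implied constants independent of $C_*$. This proves (\ref{short}) if $C_*$ is large.

The condition $\fa\cap\fe\mid\ff$ defines a coset of a sublattice of $\Lambda_\fa$. Hence $\err(\fa\cap\fe)\ll_*X^{-1}(1+(Y/\mu(\fa))^{N-1})$. Now (\ref{short2}) gives (a), and summing over dyadic ranges gives (b).

Suppose $d_i\leq s$. Then $\Lambda\to\fo_{L_i}$ has finite cokernel, and $\fa$ has a basis of vectors of length $\ll_*|\fa|^{1/D_i}$. So $\Lambda_{\fa\cap\fe}$ has a fundamental domain of diameter $\ll_*|\fe||\fa|^{1/D_i}$. Therefore $\err(\fa\cap\fe)\ll_*g(\fa)|\fe|(|\fa|/X^{\alpha_i})^{1/D_i}$, and (b) follows from (\ref{dyadic}).
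\end{proof}

Call an ideal \emph{$z$-rough} if it has no prime factor above any $p\leq z$. Write $\ff^z$ for the part of $\ff$ above the primes $p\leq z$, and $\ff^\cP$ for the part composed of primes in a set $\cP$. The following is a form of the Kubilius model.

\begin{lem}\label{model}
There is a constant $C_1\geq1$ with the following property. Let $z\geq2$ and $H\geq\log z$. Let $\cP$ be a set of primes of $\mathfrak O$ above primes $p\leq z$, and let $\pi(\fn)$ be the probability in the model that $\ff^\cP=\fn$. For $z$-rough ideals $\fa$ of $L_i$,
$$\PP(\ff^\cP=\fn,\ \fa\mid\ff)=\pi(\fn)g(\fa)\bigl(1+O(\exp(-H/\log z))\bigr)+\err(\fn,\fa).$$
The sum of $|\err(\fn,\fa)|$ over $\log|\fn|\leq H$ and $\log|\fa|\leq\alpha_i\lambda-C_1H$ is $O_*(\exp(-H))$.
\end{lem}
\begin{proof}
Impose $\fa\mid\ff$ and the required conditions above the primes dividing $|\fn|$. For each other $p\leq z$, sift out the event that a prime of $\cP$ above $p$ divides $\ff$. Its probability in the model is at most $D/p$. The fundamental lemma \cite[Lemma 6.3]{IK} gives upper and lower sieve weights of level $\exp H$, bounded by $1$, whose main terms are as stated.

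By inclusion-exclusion, each condition at $p$ is a signed sum of at most $2^D$ divisibility conditions. So, over all $\fn$, the remainder consists of $O_*(\exp(O(H)))$ sums $\sum_\fa|\err(\fa\fe)|$ with $\log|\fe|\ll H$. Apply Lemma \ref{level}(b).
\end{proof}

Fix a smooth function $\phi$ of integral $1$, positive on $(-1,1)$ and zero elsewhere. Put $\phi_h(x)=h^{-1}\phi(x/h)$. For a fixed $i$, put
$$\sigma_p(v,y)=\sum_{|\fa|=p^\nu,\ \nu\geq0}g(\fa)y^{\Omega(\fa)}|\fa|^{-v},\qquad\sigma_p=\sigma_p(0,1),$$
the sum being over ideals of $L_i$. By (\ref{powers}), $\mathcal Z(v)=\prod_p\sigma_p(v,1)$ is $\zeta_{L_i}(1+v)$ times a product which converges absolutely for $\Re v\geq-1/(8D)$. Let $c_0>0$ be its residue at $0$. By Mertens' theorem, as soon as $z$ is large in terms of the data,
\begin{equation}\label{Euler}
\prod_{p\leq z}\sigma_p\asymp c_0\log z.
\end{equation}

\begin{lem}\label{mean}
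Let $y_0\leq z\leq X$, $1\leq h\leq\lambda$ and $u\geq2h$. Let $y_p\in[0,2]$, with $y_p=1$ for $p>z$. Let $y(\fa)$ be completely multiplicative, with value $y_p$ at the primes above $p$. Then
$$\sum_\fa g(\fa)y(\fa)\phi_h(\log|\fa|-u)=c_0\prod_{p\leq z}\frac{\sigma_p(0,y_p)}{\sigma_p}\Bigl\{1+O\Bigl((\lambda/h)^{O(1)}\exp\frac{-u}{2\log z}\Bigr)\Bigr\}.$$
\end{lem}
\begin{proof}
Put $\Phi(v)=\int\phi(x)\exp(vx)dx$ and $\Pi(v)=\prod_{p\leq z}\sigma_p(v,y_p)/\sigma_p(v,1)$. The sum equals
$$\frac1{2\pi\sqrt{-1}}\int_{\Re v=1}\mathcal Z(v)\Pi(v)\Phi(hv)\exp(uv)\,dv.$$
Move the contour to $\Re v=-1/\log z$. The residue at $0$ is the main term. On the new line we have, for every $A$,
\begin{align*}
\mathcal Z(v)&\ll c_0\log z+O_*((1+|v|)^D),\\
\Pi(v)&\ll\Pi(0)(1+|v|\log z)^{O(1)},\\
\Phi(hv)&\ll_A\exp(h/\log z)(1+h|v|)^{-A}.
\end{align*}
The second bound follows from $\sum_{p\leq z}\min(1,|v|\log p)/p\ll\log(2+|v|\log z)$. Now integrate. The starred constant is absorbed by $c_0\lambda$ for large $X$.
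\end{proof}

In the rest of the proof, $\eta>0$ is a small constant. A prime of $L_i$ is \emph{large} if its norm exceeds $X^{\alpha_i-\eta}$.

\subsection{The case $d_i<2s$ for all $i$}

\begin{proof}[Proof of Theorem \ref{sieve} in this case]
Put $z=X^{\eta^3}$ and $H=\eta^2\lambda$. Let $\cG$ be the event that $\ff^z$ has no bad prime factor and $\log|\ff^z|\leq H$. In the model, the first condition has a probability $W\gg\lambda^{-\kappa}$, and conditionally on it $\log|\ff^z|$ has mean $O(\log z)$. By Markov's inequality and Lemma \ref{model}, $\PP(\cG)=W(1+O(\eta))$. The same lemma gives
\begin{equation}\label{cond}
\PP(\fq\text{ divides }\ff\mid\cG)=g(\fq)(1+O(\eta))
\end{equation}
for the $z$-rough primes $\fq$ which are not large, with negligible total error.

Let $\omega\geq\eta$ be small. Let $a_i(\omega)$ be the probability, given $\cG$, that $\ff_i$ has a large prime factor of norm at most $X^{\alpha_i+\omega}$. We claim that
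\begin{equation}\label{window}
a_i(\omega)\ll\omega^{1/4}.
\end{equation}
Apply Lemma \ref{model} with $z'=X^{\sqrt\omega}$ and $H'=\omega^{1/4}\lambda$. As above, the part of $\cG$ where $\log|\ff^{z'}|\leq H'$ has probability $W(1+O(\omega^{1/4}))$. So we may restrict to this part.
\begin{enumerate}[(i)]
\item Suppose $d_i\leq s$. The cofactor of the large prime has norm $\ll_*X^\eta$. So $\ff_i$ has no prime factor above any $p\in(X^{2\eta},z']$. In the model this event is independent of $\cG$ and has probability $O(\eta/\sqrt\omega)$.
\item Suppose $s<d_i<2s$. Fix $\ff^{z'}$, and let $\fa$ be the $z'$-rough part of the cofactor. Then $\log|\fa|$ lies within $2\omega\lambda$ of a number $u\in[\lambda/(2s),(1-1/s)\lambda]$ determined by $\ff^{z'}$. Use Lemma \ref{mean} with $h=4\omega\lambda$ and $y_p=0$ for $p\leq z'$, together with (\ref{Euler}). It shows that these ideals satisfy $\sum g(\fa)\ll h/\log z'\ll\sqrt\omega$.
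\end{enumerate}
This proves (\ref{window}).

If $d_i\leq s$, the conditional probability that $\ff_i$ has a large prime factor is $a_i(\eta)\ll\eta^{1/4}$. If $d_i>s$, let $b_i$ be the conditional probability of a prime factor of norm above $X^{1+\omega}$. By (\ref{cond}), the primes which are not large contribute at least $(1-O(\eta))\lambda$ to the conditional mean of $\log|\ff_i|$. Hence, as in Chebyshev's method,
$$(1-\eta)a_i(\omega)+(1+\omega)b_i\leq d_i/s-1+O(\eta).$$
By (\ref{budget}) and (\ref{window}),
$$\sum_{d_i>s}(a_i(\omega)+b_i)\leq\frac{1+O(\eta+\omega^{5/4})}{1+\omega}.$$
Fix $\omega$ small, and then $\eta$ much smaller. With conditional probability at least $\omega/2$, the ideal $\ff$ has no large prime factor. By (\ref{cond}), the conditional probability of a bad factor which is not large is $\ll\kappa\log(1/\eta)+o(1)$. This is less than $\omega/2$ if $\kappa_0$ is small.
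\end{proof}

\subsection{A lemma on random convolutions}

Put $\varepsilon=10^{-3}$, and fix an integer $R$ with $2^{13}(1-\varepsilon)^R\leq\varepsilon$. In this subsection and the next, $T$ is a real parameter. The use of high moments below is modelled on the study of Hooley's $\Delta$-function; see \cite{HT}.

\begin{lem}\label{random}
Let $T$ be large, $H_i=T^{1-(1-\varepsilon)^i}$ and $l_i=\log(H_{i+1}/H_i)$. For $1\leq i<R$, let $m_i\in[1.8\,l_i,2.2\,l_i]$ be an integer. Let $\nu_i$ be the convolution of $m_i$ measures $(\delta_0+\delta_x)/2$, where each $x$ is random with density $1/(l_ix)$ on $[H_i,H_{i+1}]$. All these variables are independent.

Let $\psi$ be a $C^1$ function supported in an interval of length $O(H_1)$, with $\int\psi=0$ and $\|\psi\|_1,\|\psi\|_\infty,\|\psi'\|_\infty\ll1$. Then
$$\E\|\psi*\nu_1*\cdots*\nu_{R-1}\|_\infty\ll T^{-21/20}.$$
\end{lem}
\begin{proof}
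Put $f_1=\psi$ and $f_{i+1}=f_i*\nu_i$. We have $H_{i+1}\leq T^\varepsilon H_i$ and $H_R\geq T^{1-\varepsilon}$. Since $1.8\log2>6/5$, we also have $2^{-m_i}\leq(H_i/H_{i+1})^{6/5}$.

We first bound $\|f_i\|_1$. If $|\xi|H_j\geq1$, then $\E\cos\xi x\ll1/l_j$ for the variables in $\nu_j$. Hence
$$\E|\widehat\nu_j(\xi)|^2=2^{-m_j}(1+\E\cos\xi x)^{m_j}\ll2^{-m_j}.$$
Multiplying over these $j<i$ gives
$$\E|\widehat f_i(\xi)|^2\ll T^{2\varepsilon}|\widehat\psi(\xi)|^2\bigl(H_i\min(1,|\xi|)\bigr)^{-6/5}.$$
Since $\widehat\psi(\xi)\ll T^\varepsilon|\xi|$ and $\|\psi\|_2\ll1$, we get $\E\|f_i\|_2^2\ll T^{4\varepsilon}H_i^{-6/5}$. The support of $f_i$ has length $O(H_i\log T)$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{L1}
\E\|f_i\|_1\ll T^{3\varepsilon}H_i^{-1/10}.
\end{equation}

Now condition on $f=f_i$, and put $m=m_i$ and $q=3000R$. We have $f_{i+1}(u)=2^{-m}\sum_{w\in\{0,1\}^m}f(u-w\cdot x)$. Expand the $q$-th power, and group the $q$-tuples of vertices $w$ by the dimension $r$ of their affine span. An affine space of dimension $r$ contains at most $2^r$ vertices, so there are $O(2^{m(r+1)})$ such tuples.

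In each tuple choose affinely independent vertices $w_0,\dots,w_r$, and bound the other factors by $\|f\|_\infty$. The matrix with rows $w_j-w_0$ has a nonzero integral minor of size $r$. So the variables $(w_j-w_0)\cdot x$ have joint density at most $H_i^{-r}$. The expected integral of the product is thus at most $\|f\|_\infty^{q-r-1}\|f\|_1^{r+1}H_i^{-r}$. Therefore
$$\E\int|f_{i+1}|^q\ll H_i\bigl(2^{-m}\|f\|_\infty+\|f\|_1/H_i\bigr)^q.$$

As $f'_{i+1}\ll1$, we have $\|f_{i+1}\|_\infty\ll T^{2/q}\|f_{i+1}\|_q+T^{-2}$. Removing the conditioning, we obtain
$$\E\|f_{i+1}\|_\infty\ll T^{3/q}\bigl(2^{-m_i}\E\|f_i\|_\infty+\E\|f_i\|_1/H_i\bigr)+T^{-2}.$$
Iterating and using (\ref{L1}) gives
$$\E\|f_R\|_\infty\ll T^{-6/5+4\varepsilon}+T^{7\varepsilon}\sum_{i<R}(H_i/T)^{6/5}H_i^{-11/10}\ll T^{-11/10+7\varepsilon}.\qedhere$$
\end{proof}

\subsection{The case $d_1=2s$}

By (\ref{budget}), the other $d_i$ are at most $s$. We weight $G$ by its number of factorizations $\ff_1=\fa\fb$ in which both norms are close to $X$. Each of $\fa$ and $\fb$ then nearly determines $G$, so both usually have the normal number of prime factors. By Lemma \ref{random}, the divisors of $\ff_1$ are then so evenly spread that we may move $|\fa|$ below $X$ with little change in the weight. This makes room for the sieve. We repeat the step at increasing scales.

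From now on $\sigma_p$ and $c_0$ refer to $L_1$. Put
$$T_j=\lambda^{(1-\varepsilon)^j},\quad h_j=\lambda/T_j,\quad z_j=\exp h_j,\quad \ell_j=\varepsilon\log T_j,\quad\beta=\varepsilon(1-\varepsilon)^R/500.$$
Thus $h_0=1$ and $\ell_j=\log(h_{j+1}/h_j)$. Let $T^\circ$ be a large constant, to be fixed in terms of $N$ and $D$. Until it is fixed, implied constants do not depend on it. Let $J$ be the last index with $T_J\geq T^\circ$, and let $0\leq j\leq J$. We assume $\kappa\leq\beta/(3N)$.

The $i$-th \emph{block} consists of the primes of $L_1$ above $z_i<p\leq z_{i+1}$. Let $\Omega_i(\fa)$ count the prime factors of $\fa$ in it, with multiplicity. Call $\fa$ \emph{$i$-irregular} if $|\Omega_i(\fa)-\ell_i|>\ell_i/10$. Define two events:
\begin{align*}
\cR_j&:\quad 1.8\,\ell_i\leq\Omega_i(\ff_1)\leq2.2\,\ell_i\ \text{ for all }0\leq i<j+R;\\
\cS_j&:\quad\ff\text{ has no bad prime factor above any }p\leq z_{j-1}.
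\end{align*}
The conditions $\cS_0$ and $\cS_1$ are empty. On $\cR_j$ we have
\begin{equation}\label{smooth}
\log|\ff_1^{z_i}|\ll\sum_{i'<i}\ell_{i'}h_{i'+1}\ll h_i\log T_i\qquad(i\leq j+R).
\end{equation}

In the model, $\sigma_p$ is the mean number of divisors of the part of $\ff_1$ above $p$. Let $\sigma'_p$ be the contribution to this mean from the event that no bad prime above $p$ divides $\ff$. By (\ref{powers}), $\sigma_p-\sigma'_p\leq2b(p)/p+O(p^{-3/2})$. Put
$$W(z)=\prod_{p\leq z}\sigma_p'/\sigma_p,\qquad W=W(X),\qquad W_j=W(z_{j-1}),\qquad W_0=1.$$
By (\ref{Mertens}), for $2\leq z\leq X$,
\begin{equation}\label{W}
W\leq W(z)\ll W(\lambda/\log z)^{2\kappa},\qquad W_j\ll WT_j^{3\kappa}.
\end{equation}

Put $u_0=\lambda-\beta\log\lambda$, and $u_j=\lambda-2h_j$ for $j\geq1$. Choose $u'_0=\lambda+\beta\log\lambda+O_*(1)$, independent of $G$, within $1/2$ of every value of $\log|\ff_1|-u_0$. For a weight $w$ with values in $[0,1]$, put
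$$\Delta_j(w)=\sum_{\fa\mid\ff_1}w(\fa)\phi_{h_j}(\log|\fa|-u_j),\qquad\Delta'_0(w)=\sum_{\fb\mid\ff_1}w(\fb)\phi_2(\log|\fb|-u'_0).$$
Write $\Delta_j=\Delta_j(1)$. Call $\ff_1=\fa\fb$ \emph{balanced} if $|\log|\fa|-u_0|<1$. Then $|\log|\fb|-u'_0|\leq3/2$.

Let $w_i$ be the indicator of the $i$-irregular ideals. Let $\mathcal I_i$ be the event that every balanced factorization has an $i$-irregular factor. Then
\begin{equation}\label{mirror}
\Delta_0\,1_{\mathcal I_i}\ll\Delta_0(w_i)+\Delta'_0(w_i).
\end{equation}
Note that $\mathcal I_i$ holds whenever $\Omega_i(\ff_1)\notin[1.8\,\ell_i,2.2\,\ell_i]$.

\begin{lem}\label{move}
Suppose $w(\fa)$ depends only on the $z_{j+R}$-rough part of $\fa$. Then
$$\E\bigl[1_{\cR_j\cap\cS_j}|\Delta_0(w)-\Delta_{j+1}(w)|\bigr]\ll c_0WT_j^{-1/40},$$
and the same holds with $\Delta'_0(w)$ in place of $\Delta_0(w)$.
\end{lem}
\begin{proof}
It suffices to bound the corresponding mean of $|\Delta_j(w)-\Delta_{j+1}(w)|$ by $O(c_0W_jT_j^{-1/30})$, and likewise that of $|\Delta'_0(w)-\Delta_1(w)|$. Indeed, the events $\cR_j\cap\cS_j$ decrease with $j$, so we can then sum over the indices up to $j$ and use (\ref{W}).

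Write the difference as $\sum_{\fa\mid\ff_1}w(\fa)\psi(\log|\fa|)$. The function $h_j\psi(-h_jx)$ satisfies the hypotheses of Lemma \ref{random} with $T=T_j$, for which $H_i=h_{j+i}/h_j$. Write $\ff_1=\mathfrak u\fn\mathfrak w$, where $\mathfrak u=\ff_1^{z_{j+1}}$ and $\mathfrak w$ is the $z_{j+R}$-rough part. The difference is at most
$$\tau(\mathfrak u)\tau(\mathfrak w)M(\fn),\qquad\text{where }M(\fn)=\sup_x\Bigl|\sum_{\fa\mid\fn}\psi(x+\log|\fa|)\Bigr|.$$

As $|\mathfrak w|\leq X^3$, at most $12$ of its prime factors have norm above $X^{1/4}$. The others can be grouped into at most $13$ factors of norm at most $X^{1/2}$. This gives Landreau's inequality \cite{La}
$$\tau(\mathfrak w)\ll\sum_{\fd\mid\mathfrak w,\ |\fd|\leq\sqrt X}\tau(\fd)^{13}.$$
By (\ref{smooth}), we may apply Lemma \ref{model} with $z=z_{j+R}$ and $H=\lambda/(2C_1)$. We take $\cP$ to consist of the primes of $L_1$ above $p\leq z$ and the bad primes above $p\leq z_{j-1}$. Since the weights are $X^{o(1)}$, the remainder is negligible. The main term is bounded by a product of three factors.

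The first factor is $\sum g(\fd)\tau(\fd)^{13}$, over $z$-rough $\fd$ of norm at most $\sqrt X$. By (\ref{Mertens}), (\ref{powers}) and the choice of $R$, it is $\ll T_{j+R}^{2^{13}}\leq T^\varepsilon$.

The second factor is the mean of $\tau(\mathfrak u)1_{\cS_j}$ in the model. By (\ref{Euler}) it is $\ll c_0W_jh_{j+1}$.

The third factor is the mean of $M(\fn)$ in the model, restricted to those $\fn$ with $m_i:=\Omega_i(\fn)\in[1.8\,\ell_i,2.2\,\ell_i]$ for $j<i<j+R$. Since $z_{j+1}\geq\exp\lambda^\varepsilon$, the ideals of non-squarefree norm contribute negligibly, by (\ref{powers}). Any other such $\fn$ has probability $\ll(h_{j+1}/h_{j+R})|\fn|^{-1}$. For fixed $(m_i)$, the sum of $M(\fn)/|\fn|$ is at most
$$\prod_i\frac{(2\ell_i+o(1))^{m_i}}{m_i!}\ \E\|\psi(-\,\cdot)*\nu\|_\infty.$$
Here $\nu$ is a convolution of measures $(\delta_0+\delta_{\log p})/2$, with $m_i$ primes drawn independently from $(z_i,z_{i+1}]$ with weights $\rho_1(p)/p$.

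By the prime ideal theorem, the distribution function of each $\log p$ differs negligibly from that of the density $1/(\ell_ix)$ on $[h_i,h_{i+1}]$. Coupling quantiles, we may replace one by the other with negligible error, as $\psi'\ll1$. Lemma \ref{random} then bounds the expectation by $O(T^{-21/20}/h_j)=O(T^{-1/20}/\lambda)$. The sum of the products over all $(m_i)$ is $\ll(h_{j+R}/h_{j+1})^2$. So the third factor is $\ll T^{-1/20}/h_{j+1}$.

The product of the three factors is $\ll c_0W_jT^{\varepsilon-1/20}$, as required.
\end{proof}

\begin{lem}\label{steps}
We have
\begin{enumerate}[(a)]
\item $\E[\Delta_01_{\cR_0}]\geq c_0-o(W)$;
\item $\E[\Delta_01_{\cR_j}(1_{\cS_j}-1_{\cS_{j+1}})]\leq c_0(W_j-W_{j+1})+O(c_0WT_j^{-\beta})$;
\item $\E[\Delta_01_{\cR_j\cap\cS_j\cap\mathcal I_{j+R}}]\ll c_0WT_j^{-\beta}$.
\end{enumerate}
\end{lem}
\begin{proof}
We shall use
\begin{equation}\label{Chernoff}
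w_i(\fa)\leq\sum_{y\in\{0.9,\,1.1\}}y^{\Omega_i(\fa)-y\ell_i},
\end{equation}
and the fact that $y-1-y\log y<-1/250$ for both values of $y$.

(a) Lemmas \ref{level} and \ref{mean} give $\E\Delta_0=c_0+O_*(\lambda^{-\beta/N})$. If $\cR_0$ fails, then $\mathcal I_i$ holds for some $i<R$. Let $\mathcal E$ be the set of $i$-irregular ideals $\fa$ with $\log|\fa|$ within $2$ of $u_0$ or of $u_0'$. By (\ref{Chernoff}) and Lemma \ref{mean} with $h=4$ and $z=z_{i+1}$,
$$\sum_{\fa\in\mathcal E}g(\fa)\ll_*\exp(-\ell_i/250)\leq\lambda^{-2\beta}.$$
Since $g(\fa)\geq1/|\fa|$, it follows that $\#\mathcal E\ll_*X\lambda^{-\beta}$. By (\ref{mirror}) and Lemma \ref{level}(a), $\E[\Delta_01_{\mathcal I_i}]\ll_*\lambda^{-\beta/N}$. This is $o(W)$, because $W\gg\lambda^{-2\kappa}$.

(b) We may assume $j\geq1$. By Lemma \ref{move} we may replace $\Delta_0$ by $\Delta_{j+1}$. Put $z=z_j$ and $H=h_{j+1}/C_1$. By (\ref{smooth}), we may relax $\cR_j$ to the condition that $\fn=\ff_1^z$ satisfies $\log|\fn|\leq H$.

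Write each divisor in $\Delta_{j+1}$ as $\fa_1\fa_2$, with $\fa_1\mid\fn$ and $\fa_2$ $z$-rough. Then $\log|\fa_2|\leq\lambda-C_1H$. Apply Lemma \ref{model} once for $\cS_j$ and once for $\cS_{j+1}$. In each case $\cP$ consists of the primes of $L_1$ above $p\leq z$ and the bad primes excluded by the event. The relative error is $O(\exp(-T_j^\varepsilon/C_1))=O(1/T_j)$, and the remainder is negligible.

By Lemma \ref{mean}, with $y_p=0$ for $p\leq z$, the sum over $\fa_2$ is $c_0(1+O(1/T_j))\prod_{p\leq z}\sigma_p^{-1}$. The difference of the two probabilities in the model is nonnegative for each $\fn$, so we may extend the sum to all $\fn$. The mean of $\tau(\fn)(1_{\cS_j}-1_{\cS_{j+1}})$ in the model is $(W_j-W_{j+1})\prod_{p\leq z}\sigma_p$. We obtain the bound $c_0(W_j-W_{j+1})+O(c_0W_j/T_j)$, and (\ref{W}) gives (b).

(c) Put $i=j+R$. By (\ref{mirror}) and Lemma \ref{move}, it suffices to bound $\E[\Delta_{j+1}(w_i)1_{\cR_j\cap\cS_j}]$. Apply Lemma \ref{model} as in (b), and then (\ref{Chernoff}). In Lemma \ref{mean}, take $y_p=0$ for $p\leq z_j$, $y_p=y$ on $(z_i,z_{i+1}]$, and $y_p=1$ otherwise. Its error term is $O(1)$, because $T_{i+1}$ is a fixed positive power of $T_j$. We get
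$$\E[\Delta_{j+1}(w_i)1_{\cR_j\cap\cS_j}]\ll c_0W_j\exp(-\ell_i/250)=c_0W_jT_j^{-2\beta}.$$
Now use (\ref{W}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sieve} in this case]
Let $\cG=(\cR_J\cap\cS_J)\setminus\mathcal I_{J+R}$. Note that $\cR_j\setminus\cR_{j+1}\subset\mathcal I_{j+R}$. Start from (a) in Lemma \ref{steps}, and subtract (b) for $j<J$ and (c) for $j\leq J$. The main terms telescope, so
$$\E[\Delta_01_\cG]\geq c_0W_J-O(c_0WT_J^{-\beta})-o(W).$$
Fix $T^\circ$ large enough. Since $W_J\geq W$, Lemma \ref{move} gives $\E[\Delta_{J+1}1_\cG]\geq c_0W/2$. Now $T_J\ll1$, so $\Delta_{J+1}\ll\tau(\ff_1)/\lambda$. Hence
\begin{equation}\label{lower}
\E[\tau(\ff_1)1_\cG]\gg c_0W\lambda.
\end{equation}
We also have $\tau(\ff_1)\leq8^{T_j}\tau(\ff_1^{z_j})$ for every $j$. It remains to remove the bad primes above $p>z_{J-1}$.
\begin{enumerate}[(i)]
\item On $\cG$ there is a balanced factorization in which neither factor is $(J+R)$-irregular. Each factor has norm $X^{1+o(1)}$ and at least two prime factors of norm above $z_{J+R}$. So $\ff_1$ has no large prime factor if $\eta$ is small.

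\item Suppose $\ff_i$ has a large prime factor for some $i\neq1$. Then $\ff_i$ has no prime factor above any $p\in(X^{2\eta},z_J]$. Apply Lemma \ref{model} with $z=z_J$ and $H=\lambda/(2C_1)$. Take $\cP$ to consist of these primes of $L_i$, the primes of $L_1$ above $p\leq z_J$, and the bad primes above $p\leq X^{2\eta}$. By (\ref{Mertens}), (\ref{Euler}) and (\ref{W}), the contribution to the left side of (\ref{lower}) is
$$\ll c_0\lambda\,W(X^{2\eta})\,\eta\ll c_0W\lambda\,\eta^{1/2}.$$
Fix $\eta$ so small that these contributions total at most a quarter of the lower bound (\ref{lower}).

\item Put $H=\eta\lambda/C_1$. By (\ref{smooth}), there is $j<J$ with $T_j\ll1$ such that $\log|\ff_1^{z_j}|\leq H$ on $\cG$ and $h_j\leq H$. Apply Lemma \ref{model} with $z=z_j$, taking for $\fa$ each bad prime $\fq$ above $p>z_{J-1}$ which is not large. These primes contribute
$$\ll c_0W_j\lambda\sum_\fq g(\fq)\ll c_0W\lambda(\kappa+o(1)).$$
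This is at most a quarter of the lower bound if $\kappa_0$ is small.
\end{enumerate}
So some $G$ remains for which $\ff$ has no bad prime factor.
\end{proof}

\section{Rational points under Schinzel's hypothesis}

We use Serre's consequence $({\rm H}_1)$ of (H); see \cite[Proposition 4.1]{CTSD}. Let $Q_i(u)\in k[u]$ be irreducible. Let $S$ be a finite set of places containing the archimedean ones and those above the primes $p\leq[k:\Q]\sum\deg Q_i$. Suppose the $Q_i$ are integral and primitive outside $S$. Then there is an $S$-integer $u$ with the following properties:
\begin{itemize}
\item it is arbitrarily close to prescribed values at the finite places of $S$, and arbitrarily large at the archimedean places;
\item each $Q_i(u)$ is a unit outside $S$, except perhaps at one place, where it is a uniformizer.
\end{itemize}

The proof below forces a nontrivial Frobenius class by adding auxiliary places. This idea comes from case (3) in \cite{Wei}, where it is attributed to Colliot-Th\'el\`ene and Wittenberg.

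\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{cases}, only the first assertion remains. The Galois action on the $I_\chi$ and on $I$ factors through a finite quotient. So there are a finite abelian extension $M_i/L_i$ and $\gamma_i\in\Gal(M_i/L_i)$ such that the properties in (C) hold on the whole preimage of $\gamma_i$. Let $b_i(\chi)$ be the value of $\chi(\cdot,e_i)$ there.

Let $U\subset V$ be defined by $P(t)\neq0$. For each character $\psi$ of $\Gal(M_i/L_i)$, put $B_{i,\psi}=\Cor_{L_i/k}(t-\theta_i,\psi)\in{\rm Br}(U)$. Let $m$ be $n$ times a common multiple of the orders of all the $\chi$ and $\psi$.

Take an adelic point of $V^c$ orthogonal to ${\rm Br}(V^c)$. Let $S$ contain the places of approximation, the archimedean places, and those above $p\leq2m[k:\Q]\deg P$. Enlarge $S$ so that, outside it, $c$ is a unit, $\prod p_i(t)$ is integral with separable reduction, and $K$, the $M_i$ and the $\chi$ are unramified. By Harari's formal lemma \cite{Ha}, we may enlarge $S$ again and find $x_v\in U(k_v)$ for $v\in S$, close to the given points where required, such that the invariants of each $A_\chi$ and each $B_{i,\psi}$ sum to zero over $S$.

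For each $i$, use Chebotarev's theorem to add $m-1$ new places $v$ to $S$, each lying below a place $w$ of $L_i$ of degree one with Frobenius $\gamma_i$. Choose $t_v\in k_v$ with $w(t_v-\theta_i)=1$. Then $v(P(t_v))=e_i$, so by (C) there is $x_v\in U(k_v)$ above $t_v$. By (\ref{local}), we now have
\begin{equation}\label{sums}
\sum_{v\in S}\inv_vA_\chi(x_v)=-\sum_ib_i(\chi),\qquad\sum_{v\in S}\inv_vB_{i,\psi}(x_v)=-\psi(\gamma_i).
\end{equation}

Write $t_v=t(x_v)$ for all $v\in S$. Choose an $S$-integer $t_1$ with $P(t_1)\neq0$, close to $t_v$ at the archimedean places. By strong approximation, choose an $S$-integer $t_2$ close to $t_v-t_1$ at the finite places of $S$. We require $t_2$ to be prime to $P(t_1)$ outside $S$ and to have valuation $1$ at some place outside $S$. Put
$$Q_i(u)=u^{md_i}p_i(t_1+t_2u^{-m})=N_{L_i/k}\bigl((t_1-\theta_i)u^m+t_2\bigr).$$
The polynomial inside the norm is irreducible over $L_i$ by Eisenstein's criterion, and each of its roots generates a field containing $\theta_i$. So $Q_i$ is irreducible over $k$. It is primitive outside $S$, since its extreme coefficients are $p_i(t_1)$ and $t_2^{d_i}$.

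Apply $({\rm H}_1)$ to the union of $S$ and the places dividing $t_2$, with $u$ close to $1$ at all the finite ones. Then $t_0=t_1+t_2u^{-m}$ is close to $t_v$ for every $v\in S$. By the implicit function theorem, we may move the $x_v$ into the fibre above $t_0$ without changing (\ref{sums}). Each $v\notin S$ is of one of three kinds:
\begin{enumerate}[(i)]
\item $t_0$ is integral and $P(t_0)$ is a unit;
\item $v(t_0)$ is negative and divisible by $m$;
\item $v=v_i$, the only place outside $S$ at which $p_i(t_0)$ has positive valuation, and this valuation is $1$.
\end{enumerate}
In cases (i) and (ii) the fibre has a $k_v$-point, and all our invariants vanish by (\ref{local}) and the choice of $m$.

If $v_i$ does not exist, reciprocity for the $B_{i,\psi}$ gives $\gamma_i=1$, and then $b_i(\chi)=0$. If it exists, let $w_i$ be the place of $L_i$ above it dividing $t_0-\theta_i$; it has degree one over $v_i$. Reciprocity and (\ref{sums}) give $\psi({\rm Fr}_{w_i})=\psi(\gamma_i)$ for all $\psi$, so ${\rm Fr}_{w_i}=\gamma_i$. As $v_i(P(t_0))=e_i$, the fibre has a $k_{v_i}$-point, at which $A_\chi$ has invariant $b_i(\chi)$.

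By (\ref{sums}), we have found an adelic point of the fibre orthogonal to all the $A_\chi$. Theorem \ref{Sansuc} completes the proof.
\end{proof}

\section{Closed points of small degree}

An effective zero-cycle of degree $e$ over $k_v$ is given by a point $x_v\in V^c(F_v)$, where $F_v$ is an \'etale $k_v$-algebra of degree $e$; a multiple point corresponds to a repeated factor. In Theorem \ref{B}, a closed point $x$ is \emph{close} to this cycle if it is close to $x_v$ under some isomorphism $k(x)\otimes_kk_v\simeq F_v$.

\begin{proof}[Proof of Theorem \ref{B}]
By the implicit function theorem, the $x_v$ can be moved into any dense open subset, so the statement is birational. Choose $a\in k$ with $P(a)\neq0$, and $l$ with $ln>d$. Since $t^{ln}$ is a norm, we may replace $P(t)$ by $t^{ln}P(a+b/t)$, where $b$ is a sufficiently divisible integer. This adds one linear factor and preserves (\ref{budget}). Now the $\theta_i$ are integral, $\sum d_i\leq d+1$, and $n$ divides $\deg P$.

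Let $S_0$ contain the rational primes below the finite places of approximation. Enlarge it so that, outside $S_0$, the constant $c$ is a unit, $\prod p_i(t)$ has separable reduction, and $K^{cl}/k$ is unramified. Let $\Sigma$ be the set of places of $k$ above $S_0\cup\{\infty\}$. Over any finite extension of $k_v$ with $v\notin\Sigma$, if $t$ has negative valuation, then $P(t)$ has valuation divisible by $n$ and so is a norm.

We may therefore prescribe further points $x_v$, with any algebras $F_v$ of degree $e$, at finitely many new places. At one new place, take $F_v$ to be a field. For each conjugacy class of $\Gal(K^{cl}/k)$, take a new place with that Frobenius class, and $F_v=k_v^e$. Enlarge $S_0$ and $\Sigma$ to include these places, and use the given cycles at the other places so added.

The projection $t$ is smooth where $P(t)\neq0$. After a small perturbation, $P(t(x_v))$ is invertible and $t(x_v)$ generates $F_v$, for every $v\in\Sigma$. Let $G_v$ be the characteristic polynomial of $t(x_v)$. Suppose $G$ has degree at most $e$ and, up to a scalar, is close to $G_v$. Then $k_v[t]/(G)\simeq F_v$, with the class of $t$ close to $t(x_v)$, and the fibre above it has an $F_v$-point close to $x_v$. These conditions define nonempty open sets $U_p$ for $p\in S_0$, and an open cone $U_\infty$.

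Call a prime of $L_i$ outside $S_0$ bad if its Frobenius $\sigma$ has $\delta(\sigma)>1$. The group $\Gal(K^{cl}.L_i/L_i)$ has index at most $d_i$ in $\Gal(K^{cl}/k)$. By Chebotarev's theorem, the hypothesis of Theorem \ref{sieve} holds with $\kappa\leq(d+1)\kappa(K/k)$, provided $\kappa_1$ is small. Let $G$ be the resulting polynomial, $k'=k[t]/(G)$, and $t_0\in k'$ the class of $t$.

By the conditions at the new places, $k'$ is a field of degree $e$, and $\Gal(K^{cl}.k'/k')$ meets every conjugacy class of $\Gal(K^{cl}/k)$. By Jordan's lemma the two groups are equal. Hence $\Sha$ also vanishes over $k'$.

Let $w$ be a place of $k'$ not above $\Sigma$. If $w(t_0)<0$, or if $P(t_0)$ is a unit at $w$, then $P(t_0)$ is a local norm. Otherwise $t_0$ reduces to a root of some $p_i(t)$. The map $\theta_i\mapsto t_0\bmod w$ then defines a prime $\fp$ of $L_i$ whose residue field embeds in that of $w$. As $G(t_0)=0$, the prime $\fp$ divides $G(\theta_i)$, so it is not bad. The element ${\rm Fr}_w$ is conjugate to a power of ${\rm Fr}_\fp$. Hence $\delta({\rm Fr}_w)=1$, and again $P(t_0)$ is a local norm.

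Thus the fibre above $t_0$ has points in all completions of $k'$. By Theorem \ref{Sansuc} over $k'$, it has a $k'$-point close to the $x_v$ for $v\in\Sigma$. Since $t_0$ generates $k'$, this is a closed point of degree $e$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
We have $\Sha=0$ for $S_n$ \cite{Vo}, for $A_n$ with $n\geq8$ \cite{Mac}, and in prime degree \cite[Proposition 9.1]{CTS}.

For a prime $q\mid n$, the proportion of elements of $S_n$ with all cycle lengths divisible by $q$ is the coefficient of $x^n$ in $(1-x^q)^{-1/q}$. It equals
$$\prod_{j=1}^{n/q}\Bigl(1-\frac{1-1/q}{j}\Bigr)\leq\frac1q\prod_{j=2}^{n/q}\Bigl(1-\frac1{2j}\Bigr)\ll n^{-1/2}.$$
So $\kappa(K/k)\ll n^{-1/2}\log n$ for $S_n$ and $A_n$; compare \cite{Sh}. For $K=k(\sqrt[n]a)$ with $n$ prime, only translations of $\Z/n$ can have $\delta>1$, so $\kappa(K/k)\leq[k:\Q]/(n-1)$.

Now apply Theorem \ref{B} with $e=\lceil d/2\rceil-1$ and $e=\lceil d/2\rceil$ for (a), and with $e=1$ for (b).
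\end{proof}

\end{document}
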